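\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\nl}[1]{\|#1\|_{(\lambda)}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Duality and CR homeomorphisms]{Duality and the smoothness of CR homeomorphisms in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $\wt M$ be compact smooth generic submanifolds of $\C^n$, of any codimension, each consisting of a single CR orbit. We prove that a CR homeomorphism between them is a $C^\infty$ diffeomorphism as soon as it and its inverse are H\"older continuous of some order greater than $1/2$. We assume no pseudoconvexity, nondegeneracy or finite type, and no regularity of a projection. Without compactness, we show that the singular support of such a map is a local maximum set.
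\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper concerns the question that gave rise to the regularity theory of the Bergman projection: when is an equivalence between smooth boundaries necessarily smooth? Fefferman \cite{Fef} answered it for strictly pseudoconvex domains. Bell and Ligocka \cite{BL} showed that Condition R, global regularity of the Bergman projection, is enough. Under this condition, Sobolev norms of holomorphic functions can be computed by pairing with other holomorphic functions. This duality is the basis of the smoothing theorems of Herbig, McNeal and Straube \cite{HMS}. But Condition R can fail \cite{Bar84,Chr}, and a CR manifold of higher codimension bounds no domain to begin with.

We show that a local form of the duality, valid with no geometric hypothesis beyond wedge extendability, is enough to prove smoothness of CR maps with some initial regularity.

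A submanifold $M\subset\C^n$ is \emph{generic} if $T_pM+iT_pM=\C^n$ at each point. A curve in $M$ is \emph{horizontal} if it is tangent to $TM\cap iTM$. We call $M$ \emph{globally minimal} if it is a single CR orbit, that is, if any two points are joined by a piecewise smooth horizontal curve. A \emph{CR homeomorphism} is a homeomorphism $F$ such that the components of $F$ and of $F^{-1}$ are CR functions. Smooth always means $C^\infty$.

\begin{theorem}\label{T:main}
Let $M,\wt M\subset\C^n$ be compact, smooth, generic, globally minimal submanifolds. Let $F:M\to\wt M$ be a CR homeomorphism such that $F$ and $F^{-1}$ are of class $C^\alpha$ for some $\alpha>1/2$. Then $F$ is a smooth diffeomorphism.
\end{theorem}

In particular, every $C^1$ CR diffeomorphism between such manifolds is smooth. The manifolds may contain complex curves and open Levi-flat pieces. For example, compact connected hypersurfaces in $\C^n$, $n\ge2$, are globally minimal (see \cite{MP}), and hence so are all their products.

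Theorem \ref{T:main} follows from a local result. A locally closed set $\Sigma\subset\C^n$ is a \emph{local maximum set} if no smooth function that is strictly plurisubharmonic near a point $p\in\Sigma$ has, when restricted to $\Sigma$, a local maximum at $p$; compare \cite{Slo}. Complex curves are examples. The function $|z|^2$ shows that a compact local maximum set is empty.

\begin{theorem}\label{T:local}
Let $M,\wt M\subset\C^n$ be smooth, generic, globally minimal submanifolds, not necessarily compact. Let $F:M\to\wt M$ be a CR homeomorphism such that $F$ and $F^{-1}$ are locally of class $C^\alpha$ for some $\alpha>1/2$. Then the singular support of $F$ is a local maximum set.
\end{theorem}

The singular support need not be empty; see Remark \ref{R:examples}. There is an immediate criterion for it to be so. A compact set $K$ has Catlin's property (P) if for every $A$ there is a smooth function near $K$, with values in $[0,1]$, whose complex Hessian is at least $A$ on $K$.

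\begin{corollary}\label{C:P}
In Theorem \ref{T:local}, suppose that every point of $M$ has a compact neighborhood in $M$ with property (P). Then $F$ is a smooth diffeomorphism.
\end{corollary}

This applies, for instance, whenever $M$ lies in the boundary of a smoothly bounded pseudoconvex domain of finite type \cite{Cat}.

The proof of Theorem \ref{T:local} has three steps. Extend $F$ holomorphically to a wedge with edge $M$, and let $u=\det dF$.

The first step is the local duality, Proposition \ref{P:duality}. The part of a CR function $V$ at frequencies above $\lambda$ is measured by an integral $\int\chi^2V\bar g$, where $\chi$ is a cutoff and $g$ is again a CR function of high frequency. As in \cite{HMS}, derivatives in a single complex transversal direction suffice. We use a constant holomorphic vector field, so no commutators with the Cauchy--Riemann equations arise. This device goes back to Barrett \cite{Bar86}.

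The second step, Proposition \ref{P:change}, is a version in higher codimension of the change of variables in Bell's argument \cite{Bell}. For every smooth $\psi$ on $\wt M$, the function $u\cdot\psi\circ F$ is almost orthogonal to CR functions of high frequency. The exponent $1/2$ is used here. The differential of $F$ may be unbounded, but its unbounded entries drop out of the Jacobian.

Suppose for a moment that the cutoffs could be ignored. Taking $\psi$ holomorphic, the two steps would show that $u\cdot\psi\circ F$ is smooth. The third step controls the error caused by the cutoffs. Let $s(x)$ be the Sobolev regularity of $(u,F)$ at $x$, and suppose that $s-\phi\circ F$ has a local minimum, with $\phi$ strictly plurisubharmonic. We take $\psi=\lambda^{\ell}$, where $\ell$ is the Levi polynomial of $\phi$. After this multiplication, the high frequencies are concentrated at the minimum point, with a power of $\lambda$ to spare where the cutoffs vary. The regularity at that point then improves, a contradiction. The resulting minimum principle resembles that of Duistermaat and H\"ormander \cite{DH} for Sobolev regularity along two-dimensional bicharacteristics. The use of a strictly plurisubharmonic function to gain global regularity is in the spirit of Kohn \cite{Kohn}.

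\medskip

The earlier results known to us that give smoothness of a CR map at \emph{every} point assume Condition R, or some nondegeneracy or finite type condition. For hypersurfaces, see Nirenberg--Webster--Yang \cite{NWY}, Pinchuk--Tsyganov \cite{PT} and Bell--Catlin \cite{BC}. In higher codimension the closest results are those of Forstneri\v{c} \cite{For} and Tumanov \cite{Tum01} for strictly pseudoconvex manifolds, and of Lamel \cite{Lam} for finitely nondegenerate maps. Several of these results need less initial regularity than ours. Lamel and Mir \cite{LM} obtain smoothness on a dense open set for very general targets. For proper maps between bounded domains with real-analytic boundaries, Edigarian \cite{Edi} has recently removed every initial regularity assumption.

Our theorems do require initial regularity. We do not know whether the exponent $1/2$ can be lowered in arbitrary codimension, and we do not settle the extension problem for biholomorphisms of arbitrary smoothly bounded domains.

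\medskip

Section \ref{S:2} fixes notation and proves the local duality. In Section \ref{S:3} we state Proposition \ref{P:change} and deduce the two theorems from it. That proposition is proved in Section \ref{S:4}. Section \ref{S:5} contains the proof of Corollary \ref{C:P} and some examples.

\section{Wedges, Sobolev norms, and duality}\label{S:2}

Let $M\subset\C^n$ be generic of codimension $d\ge1$, and put $m=n-d$. After an affine change of coordinates, a given point of $M$ is the origin, $z=(z',z'')\in\C^m\times\C^d$, and
\[
M=\{r=0\},\qquad r=\im z''-\varphi(z',\re z''),\qquad \varphi(0)=0,\quad d\varphi(0)=0 .
\]
We use the real coordinates $x=(z',\re z'')\in\R^{2m+d}$ and $y=r\in\R^d$.

A \emph{wedge} is a set $W=\{x\in U,\ y\in\Gamma\}$, where $U$ is a ball about $0$ and $\Gamma$ is a truncated open convex cone. Its \emph{edge} is $U\times\{0\}$. A \emph{smaller} wedge has smaller radius and height, and a relatively compact set of directions. Wedges are always taken to have small radius and height. If the coordinates are recentered at another point of the edge, then $W$ contains a wedge in the new coordinates.

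Let $\mathcal A(W)$ denote the bounded holomorphic functions on $W$ that are continuous up to the edge. Global minimality enters only through the following theorem of Merker \cite{Mer} and J\"oricke \cite{Jor}, which extends Tumanov's theorem \cite{Tum88}; see also \cite{MP}.

\begin{quote}
\emph{If $M$ is smooth, generic and globally minimal, then at each point of $M$ there is a wedge $W$ such that every continuous CR function on $M$ extends to an element of $\mathcal A(W)$.}
\end{quote}

Fix a unit vector $e$ pointing into $\Gamma$ and put $T=-i\sum e_j\,\partial/\partial z''_j$. For holomorphic $f$,
\begin{equation}\label{E:T}
Tf=-\sum_j e_j\frac{\partial f}{\partial y_j}=-i\sum_j\mu_j(x)\frac{\partial f}{\partial x''_j},
\end{equation}
where $x''=\re z''$ and the $\mu_j$ are smooth, with $\mu_j(0)=e_j$. So $T$ acts on holomorphic functions as a tangential field.

We will sometimes straighten the slices $z'=\mathrm{const}$. Let $\Psi:\C^d\to\C^d$ be an almost analytic extension of $\sigma\mapsto \sigma+i\varphi(z',\sigma)$, depending smoothly on $z'$, and put
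\begin{equation}\label{E:slice}
f^\flat(\zeta)=f(z',\Psi(\zeta)).
\end{equation}
This function is defined on a wedge with edge in $\R^d$ and a slightly smaller cone. If
\[
[f]_k:=\sup_W|y|^k|f|
\]
is finite, then $\bar\partial f^\flat$ and all its derivatives are $O([f]_k|\im\zeta|^l)$ for every $l$. The quantity $[f]_k$ plays the role of a negative Sobolev norm, as the following standard lemma shows; compare \cite[Chapters VII, VIII]{BER}.

\begin{lemma}\label{L:bv}
Let $f$ be holomorphic on $W$, with $[f]_k<\infty$.
\begin{itemize}
\item[(a)] For $\psi\in C_0^\infty(U)$, the integral $\int\psi(x)f(x,te)\,dx$ has a limit as $t\to0$, of modulus at most $C_k\|\psi\|_{C^{k+1}}[f]_k$.
\item[(b)] There is $c_0>0$, depending only on $W$, such that for $f\in\mathcal A(W)$, $\theta\in C_0^\infty(U)$ and all $l$, the boundary values satisfy
\[
|\widehat{\theta f}(\xi)|\le C_{k,l,\theta}\,[f]_k\langle\xi\rangle^{-l}\qquad\text{if } e\cdot\xi''\le c_0|\xi|.
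\]
\end{itemize}
\end{lemma}

\begin{proof}
Denote the integral in (a) by $I(t)$. By \eqref{E:T} and integration by parts, $|I^{(l)}(t)|\lesssim\|\psi\|_{C^l}[f]_k\,t^{-k}$. Taylor's formula of order $k$ about a fixed $t>0$ gives (a).

In (b), the tangential Cauchy--Riemann equations are elliptic where $|\xi'|\ge|\xi''|$, which gives the estimate there. For the remaining $\xi$, if $c_0$ is small, there is a unit vector $\eta$ near $e$ with $\xi''\cdot\eta\le-c_0|\xi''|$. On each slice, extend $\theta$ almost analytically and use Stokes' theorem to move the integral of $\theta f^\flat e^{-i\xi''\cdot\zeta}$ in the direction $i\eta$.
\end{proof}

Write $\|\cdot\|$ for the $L^2$ norm in $x$. For a fixed integer $N\ge1$ and a parameter $\lambda\ge2$, set
\[
\omega_\lambda(\xi)=\Big(\frac{\langle\xi\rangle}{\lambda+\langle\xi\rangle}\Big)^N,\qquad \nl f=\|\omega_\lambda(D)f\| .
\]
Constants implied by $\lesssim$ never depend on $\lambda$. For $0\le s\le N$ we have $\nl f\le\lambda^{-s}\|f\|_{H^s}$. Conversely, if $\nl f\lesssim\lambda^{-s}$ for all $\lambda$, then $f\in H^{s'}$ for every $s'<s$. Multiplication by a test function is bounded in these norms, uniformly in $\lambda$.

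\begin{lemma}\label{L:moser}
Let $\Phi(x,v)$ be smooth and vanish for $x$ outside a fixed compact set. For every bounded vector-valued $v\in L^2$,
\[
\nl{\Phi(\cdot,v)}\lesssim\|\Phi\|_{C^N}(1+\sup|v|)^N\big(\nl v+\lambda^{-N}\big).
\]
\end{lemma}

\begin{proof}
Let $v_1$ be a smooth truncation of $v$ to frequencies $\lesssim\lambda$. Then $\sup|v_1|\lesssim\sup|v|$ and $\|v-v_1\|+\lambda^{-N}\|v_1\|_{H^N}\lesssim\nl v$. Estimate $\Phi(\cdot,v)-\Phi(\cdot,v_1)$ in $L^2$ by the mean value theorem. Estimate $\Phi(\cdot,v_1)$ in $H^N$ by the chain rule and the Gagliardo--Nirenberg inequalities.
\end{proof}

We can now state the duality. Let $W$ be smaller than a wedge $W_0$. Let $U_1\subset U$ be a compact neighborhood of $0$, and let $\theta\in C_0^\infty(U)$ equal $1$ near $U_1$. Fix a smooth function $\varpi$ with $\varpi(0)=1$, and write
\[
(f,g)=\int f\,\bar g\,\varpi\,dx .
\]

\begin{proposition}\label{P:duality}
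There is a real $\chi\in C_0^\infty(U_1)$, equal to $1$ near $0$, with the following property. For every $V\in\mathcal A(W_0)$ and $\lambda\ge2$ there is $g\in\mathcal A(W)$ such that, with $S=\sup_{W_0}|V|$,
\begin{align}
[g]_{2N}&\lesssim\lambda^{-2N}S,\label{E:g1}\\
|(f,g)|&\lesssim\nl f\nl{\theta V}+\lambda^{-2N}S\|f\|\quad\text{for $f\in L^2$ supported in }U_1,\label{E:g2}\\
\nl{\chi V}^2&\lesssim|(\chi^2V,g)|+\lambda^{-1/2}\nl{\theta V}^2+\lambda^{-N}S^2 .\label{E:g3}
\end{align}
The constants do not depend on $V$.
\end{proposition}

\begin{proof}
We first construct $g$ by holomorphic operations, and then identify it on the edge with the image of $V$ under a pseudodifferential operator.

For a small fixed $\delta>0$ define
\[
Af(x,y)=\lambda\int_0^\delta e^{-\lambda t}f(x,y+te)\,dt,\qquad \tau f(x,y)=e^{-\lambda\delta}f(x,y+\delta e).
\]
These operators preserve holomorphy and commute with each other and with $T$. By \eqref{E:T}, $(\lambda+T)A=\lambda(1-\tau)$. Put
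\[
g=\lambda^{-2N}T^{2N}A^{2N}V=(1-A-\tau)^{2N}V .
\]
The second expression shows that $g\in\mathcal A(W)$. The first, with Cauchy's estimates, gives \eqref{E:g1}. Moreover,
\begin{equation}\label{E:ode}
(\lambda+T)^{2N}g=T^{2N}(1-\tau)^{2N}V .
\end{equation}
On the edge, the right side differs from $T^{2N}V$ by a function whose derivatives of all orders are $O(S)$.

For a weight $\omega$ that is a product of powers of $\langle\xi\rangle$ and $\lambda+\langle\xi\rangle$, let $\mathcal S(\omega)$ be the class of symbols with $|\partial_x^\beta\partial_\xi^\gamma p|\lesssim\omega\langle\xi\rangle^{-|\gamma|}$. The usual calculus holds in these classes, uniformly in $\lambda$ \cite[Chapter XVIII]{Hor}.

By \eqref{E:T}, the symbol of $T$ is $\sum\mu_j(x)\xi''_j$. Extend the $\mu_j$ to all $x$, keeping them close to $e_j$. Patching this symbol with $\langle\xi\rangle$ gives $\mu\in\mathcal S(\langle\xi\rangle)$ which agrees with it for large $\xi$ with $e\cdot\xi''\ge c_0|\xi|/2$, and which satisfies
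\[
\re\mu\gtrsim\langle\xi\rangle,\qquad |\arg\mu(x,\xi)|\lesssim|x| .
\]
Let $\Lambda=\mu(x,D)$ and
\[
E=(\lambda+\Lambda)^{2N}(\theta g)-\Lambda^{2N}(\theta V).
\]
By Lemma \ref{L:bv}(a) and \eqref{E:g1}, $E$ is $O(S)$ in a fixed Sobolev space of negative order. By Lemma \ref{L:bv}(b) and \eqref{E:g1}, replacing $\Lambda$ by $T$ changes $E$ by $O(S)$ in every Sobolev norm. So \eqref{E:ode} shows that all derivatives of $E$ are $O(S)$ near $U_1$.

Let $B$ be a parametrix of $(\lambda+\Lambda)^{2N}$, with symbol in $\mathcal S((\lambda+\langle\xi\rangle)^{-2N})$ and a uniformly smoothing remainder. The operators $\lambda^{2N}B$ form a bounded family of order $0$, so they are uniformly pseudolocal. Applying $B$ to $E$, and using \eqref{E:g1} for the remainder, we obtain
\begin{equation}\label{E:Q}
g=Q(\theta V)+O(\lambda^{-2N}S)\quad\text{on }U_1,\qquad Q=B\Lambda^{2N}.
\end{equation}
The symbol of $Q$ lies in $\mathcal S(\omega_\lambda^2)$, which proves \eqref{E:g2}.

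Modulo $\mathcal S(\omega_\lambda^2\langle\xi\rangle^{-1})$, that symbol is $q=(\mu/(\lambda+\mu))^{2N}$. Since $|\arg q|\le2N|\arg\mu|$, there is $c_1>0$ with $\re(\bar\varpi q)\ge2c_1\omega_\lambda^2$ for all $x$ in a neighborhood of $0$ independent of $\lambda$. Take $\chi$ supported there. Then $\chi\,(\re(\bar\varpi q)-c_1\omega_\lambda^2)^{1/2}\in\mathcal S(\omega_\lambda)$, and the calculus gives G\aa rding's inequality
\[
\re\big(\chi^2V,Q(\theta V)\big)\ge c_1\nl{\chi V}^2-C\nl{\langle D\rangle^{-1/2}\theta V}^2 .
\]
Splitting the frequencies at $\langle\xi\rangle=\lambda^{1/2}$ bounds the last squared norm by $\lambda^{-1/2}\nl{\theta V}^2+\lambda^{-N}\|\theta V\|^2$. Together with \eqref{E:Q}, this proves \eqref{E:g3}.
\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:local}}\label{S:3}

Let $F$ be as in Theorem \ref{T:local}. Choose coordinates $z$ at $p\in M$ and $w$ at $F(p)\in\wt M$ as in Section \ref{S:2}. Objects attached to $\wt M$ carry a tilde. The H\"older hypothesis is used only through the next proposition.

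\begin{proposition}\label{P:change}
Extend $F$ holomorphically to a wedge $W_0$ at $p$, continuously up to the edge. Let $W$ be a smaller wedge, of sufficiently small radius and height.
\begin{itemize}
\item[(i)] The function $u=\det dF$ belongs to $\mathcal A(W)$ and is bounded away from zero. If $F$ is smooth near a point of the edge, then so is $u$, and $F$ is a local diffeomorphism there.
\item[(ii)] There are a neighborhood $\wt U\Subset F(U)$ of $F(p)$ in $\wt M$ and a smooth $\varpi$ with $\varpi(0)=1$ such that, for all $k\geq0$, $\psi\in C_0^\infty(\wt U)$ and $g\in\mathcal A(W)$,
\begin{equation}\label{E:bell}
\big|(u\cdot\psi\circ F,\,g)\big|\le C_k\|\psi\|_{C^{k+m+1}}\,[g]_k .
\end{equation}
\end{itemize}
\end{proposition}

We postpone its proof to Section \ref{S:4}. For $x\in U$ define
\[
s(x)=\sup\{s\ge0:\ u\text{ and }F\text{ are in }H^s\text{ near }x\}\in[0,\infty].
\]
This function is lower semicontinuous. By (i), the singular support $\Sigma$ of $F$ meets $U$ in the closure of $\{s<\infty\}$.

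\begin{lemma}\label{L:min}
Let $s(x_0)<\infty$, and let $\phi$ be smooth and strictly plurisubharmonic near $F(x_0)$. Then $s-\phi\circ F$ does not have a local minimum at $x_0$.
\end{lemma}

\begin{proof}
Suppose that it does. Recenter the coordinates at $x_0$ and $F(x_0)$, keeping the same holomorphic extension of $F$. This multiplies $u$ by a constant and does not change $s$.

Put $s_0=s(0)$. Taylor's formula for $\phi$ gives $\kappa>0$ and a holomorphic polynomial $\ell$ with $\ell(0)=0$ such that, near $0$,
\begin{equation}\label{E:lower}
s\ge s_0+\re\ell(F)+\kappa|F|^2 .
\end{equation}
Shrink $W_0$ so that \eqref{E:lower} holds on its edge, $u\in\mathcal A(W_0)$, and $|\ell(F)|+\kappa|F|^2\le1$ on $W_0$. Fix an integer $N\ge2s_0+4$. Take $W$, $\wt U$ and $\varpi$ from Proposition \ref{P:change}. Then take $U_1\supset F^{-1}(\wt U)$, $\theta$ and $\chi$ as in Proposition \ref{P:duality}.

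With $F_0=1$ and $F=(F_1,\dots,F_n)$, consider the holomorphic functions
\[
V_j=u\,\lambda^{\ell(F)}F_j,\qquad 0\le j\le n .
\]
They are $O(\lambda)$ on $W_0$.

\emph{Step 1: a first bound.} Let $\eta(x,w)$ be smooth and vanish for $x$ outside a compact subset of $U$. Suppose that $|F|\ge\rho\geq 0$ on the support of $\eta(\cdot,F)$. We claim that for every $\varepsilon>0$,
\begin{equation}\label{E:first}
\nl{\eta(\cdot,F)V_j}\lesssim\lambda^{-s_0-\kappa\rho^2+\varepsilon}.
\end{equation}
By a partition of unity, it suffices to work in an arbitrarily small neighborhood of a point $x_1$ of that support. There we may cut off $\lambda^{\ell(w)}$ to a small neighborhood of $F(x_1)$, so that its $C^N$ norm is $O(\lambda^{\re\ell(F(x_1))+\varepsilon/2})$. After localization,
\[
\nl{(u,F)}\lesssim\lambda^{-\min(s(x_1),N)+\varepsilon/2}.
\]
The right side of \eqref{E:lower} is at most $N$, so it bounds $\min(s,N)$ from below. Lemma \ref{L:moser} now gives \eqref{E:first}.

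\emph{Step 2: improvement by duality.} Let $V$ be one of the $V_j$, and let $g$ be the function given by Proposition \ref{P:duality}. Choose $\psi_0\in C_0^\infty(\wt U)$ equal to $1$ near $0$, and write
\[
(\chi^2V,g)=\big(\psi_0(F)V,g\big)+\big((\chi^2-\psi_0(F))V,g\big).
\]
We have $\psi_0(F)V=u\cdot\psi\circ F$, where $\psi=\psi_0\lambda^\ell w_j$ and $w_0=1$. Every $C^k$ norm of $\psi$ is $O(\lambda^2)$. By \eqref{E:bell} and \eqref{E:g1}, the first term is $O(\lambda^{3-2N})$.

The function $\chi^2-\psi_0(F)$ vanishes near $0$. Since $F$ is injective, $|F|\ge\rho$ on its support for some $\rho>0$. By \eqref{E:g2} and \eqref{E:first}, the second term is
\[
O\big(\lambda^{-2s_0-\kappa\rho^2+2\varepsilon}+\lambda^{2-2N}\big).
\]
The last two terms of \eqref{E:g3} are $O(\lambda^{-2s_0-1/2+2\varepsilon}+\lambda^{2-N})$. Taking $\varepsilon$ small, we find $\gamma\in(0,1)$ such that
\begin{equation}\label{E:gain}
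\nl{\chi V_j}\lesssim\lambda^{-s_0-\gamma},\qquad 0\le j\le n .
\end{equation}

\emph{Step 3: removal of the multiplier.} Let $\varepsilon>0$ be arbitrary again. Choose a cutoff $\chi_1$, equal to $1$ near $0$, supported where $\chi=1$ and $|\ell(F)|\le\varepsilon$. Put $v=(v_0,v')=\chi_1\cdot(V_0,\dots,V_n)$. Then $\sup|v|\lesssim\lambda^\varepsilon$ and $\nl v\lesssim\lambda^{-s_0-\gamma}$. Where $\chi_1=1$, we have $|v_0|\gtrsim\lambda^{-\varepsilon}$ and
\[
F=v'/v_0,\qquad u=v_0\,\lambda^{-\ell(v'/v_0)} .
\]
Cut off the right sides, as functions of $v$, to the region where
\[
\lambda^{-\varepsilon}\lesssim|v_0|\lesssim\lambda^\varepsilon,\qquad |v'/v_0|\lesssim1,\qquad |\ell(v'/v_0)|\le2\varepsilon.
\]
The resulting functions have $C^N$ norm $O(\lambda^{C\varepsilon})$, with $C$ depending only on $N$.

Let $\chi_2$ equal $1$ near $0$ and be supported where $\chi_1=1$. If $\varepsilon$ is small enough, Lemma \ref{L:moser} gives $\nl{\chi_2\cdot(u,F)}\lesssim\lambda^{-s_0-\gamma/2}$ for all $\lambda\geq2$. Hence $s(0)\ge s_0+\gamma/2$, a contradiction.
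\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
By Proposition \ref{P:change}(i), applied to $F$ and to $F^{-1}$, the singular support of $F^{-1}$ is $F(\Sigma)$. The hypotheses are symmetric, so it suffices to prove that $F(\Sigma)$ is a local maximum set.

Suppose that a strictly plurisubharmonic $\phi$ has a local maximum on $F(\Sigma)$ at $F(p)=0$, with $\phi(0)=0$. Subtracting a small multiple of $|w|^2$ makes the maximum strict. So there are a closed ball $K\subset U$ about $p$ and $\beta>0$ such that $\phi$ is strictly plurisubharmonic near $F(K)$ and $\phi\circ F\le-2\beta$ on $\Sigma\cap\partial K$.

Since $p\in\Sigma$, there is $x_1\in K$ with $s(x_1)<\infty$ and $\phi(F(x_1))>-\beta$. Choose $A>s(x_1)/\beta$. The lower semicontinuous function $s-A\,\phi\circ F$ is less than $2A\beta$ at $x_1$. It is at least $2A\beta$ on $\partial K$, because $s\ge0$ everywhere and $s=\infty$ off $\Sigma$. It therefore has a finite minimum in the interior of $K$. This contradicts Lemma \ref{L:min}.
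\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The singular supports of $F$ and $F^{-1}$ are compact local maximum sets. Hence they are empty.
\end{proof}

\section{Change of variables under a H\"older CR map}\label{S:4}

We may assume that $1/2<\alpha<1$. Throughout this section we pass to smaller wedges when necessary.

\subsection{Estimates in a wedge}

Put $\vartheta=2i\,\partial r$. This $\C^d$-valued $(1,0)$-form equals $dz''$ at $0$. It satisfies $\im\vartheta=dr$, so it is real on the level sets of $r$. The forms $(dz',\vartheta)$ are a coframe whose coefficients do not depend on $y$. Let $L_1,\dots,L_m$ be the $(1,0)$ fields with $L_jz'_k=\delta_{jk}$ and $\vartheta(L_j)=0$.

\begin{lemma}\label{L:holder}
Let $f\in\mathcal A(W)$ have boundary values in $C^\alpha$. The following hold on a smaller wedge.
\begin{itemize}
\item[(a)] $|\nabla^kf|\lesssim|y|^{\alpha-k}$ for $k\ge1$, and $|\nabla L_jf|\lesssim|y|^{\alpha-3/2}$. In particular, $L_jf$ is continuous up to the edge.
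\item[(b)] If $|\re f(x,0)|\lesssim|x-x_0|^{2\alpha}$, then $|\partial_{z''}^2f(x_0,y)|\lesssim|y|^{2\alpha-2}$.
\end{itemize}
The constants depend only on the wedges, on $\sup|f|$, and on the constants in the hypotheses.
\end{lemma}

\begin{proof}
Fix $z'$ and consider $f^\flat$ from \eqref{E:slice}, defined over a cone $\Gamma_1$. Let $\theta$ be a real cutoff equal to $1$ near the smaller edge. As in Lemma \ref{L:bv}, the Fourier transform of $\theta f^\flat|_{\R^d}$ decreases rapidly off the dual cone $\Gamma_1^\circ$.

Choose a symbol $\nu(\xi)$, homogeneous of degree $0$ and equal to $1$ near $\Gamma_1^\circ$. Take it supported where $\xi\cdot\eta\gtrsim|\xi||\eta|$ for all $\eta$ in a smaller cone $\Gamma_2$. The kernel
\[
\mathcal K(\zeta)=(2\pi)^{-d}\int e^{i\xi\cdot\zeta}\nu(\xi)\,d\xi
\]
is holomorphic for $\im\zeta\in\Gamma_2$, and satisfies $|\nabla^k\mathcal K(\zeta)|\lesssim|\zeta|^{-d-k}$ there.

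Let $h$ be the boundary value of either $f^\flat$ or $2\re f^\flat$. Since $\nu$ vanishes near $-\Gamma_1^\circ$, in both cases $f^\flat-\mathcal K*(\theta h)$ has smooth boundary values where $\theta=1$.

All derivatives of this difference are $O(\sup|f|)$ on a smaller wedge. To see this, subtract an almost analytic extension of its boundary values and restrict to a half-disc $\{\sigma+t\eta:\ t\in\C,\ \im t>0\}$. The restriction vanishes on the diameter and its $\bar\partial$ is flat there. Its extension by zero is therefore smooth, and so it is flat, uniformly in $\sigma$ and $\eta$. Interior estimates then bound the derivatives in all directions.

It follows that if $|h(\sigma)|\lesssim|\sigma-\sigma_0|^\beta$ with $0<\beta<k$, then
\[
|\nabla^kf^\flat(\zeta)|\lesssim|\im\zeta|^{\beta-k}\qquad\text{for }|\zeta-\sigma_0|\lesssim|\im\zeta| .
\]
Apply this to $f-f(x_0,0)$ with $\beta=\alpha$ and $k=1$. We get $|\partial_{z''}f|\lesssim|y|^{\alpha-1}$, hence $|f(x,y)-f(x,0)|\lesssim|y|^\alpha$. Cauchy's estimates give the first part of (a). The case $h=2\re f^\flat$, $\beta=2\alpha$, $k=2$ gives (b).

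Finally, the disc through $z$ in the direction $L_j(z)$, with radius a small multiple of $|y|^{1/2}$, stays in the wedge at height comparable to $|y|$. Cauchy's estimate for $\partial f/\partial z_k$ on this disc gives the second part of (a). This is Stein's gain in the complex tangential directions \cite{Ste}.
\end{proof}

\subsection{The differential at the edge}

Write the differential of $F$ in the coframes $(dz',\vartheta)$ and $(dw',\wt\vartheta)$:
\begin{equation}\label{E:blocks}
F^*dw'=a\,dz'+b\,\vartheta,\qquad F^*\wt\vartheta=b'\,dz'+c\,\vartheta .
\end{equation}
Put $R=\wt r\circ F$, so that $F^*\wt\vartheta=2i\,\partial R$.

\begin{lemma}\label{L:blocks}
The matrices $a$ and $c$ are continuous up to the edge, and $c$ is real there. Uniformly in $x$, and for every $\varepsilon>0$,
\begin{equation}\label{E:off}
R=c(x,0)\,y+o(|y|),\qquad |b|\lesssim|y|^{\alpha-1},\qquad |b'|\lesssim|y|^{1/2-\varepsilon}.
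\end{equation}
In particular, $|b|\,|b'|\to0$ uniformly as $y\to0$.
\end{lemma}

\begin{proof}
The claims about $a$ and $b$ follow from Lemma \ref{L:holder}(a).

Fix $x_0$ and put $w_0=F(x_0,0)$. The function $H=\partial\wt r_{w_0}(F-w_0)$ is holomorphic. Since $R=0$ on the edge, $\re H=O(|F-w_0|^2)=O(|x-x_0|^{2\alpha})$ there. By Lemma \ref{L:holder}, all second derivatives of $H$ at $(x_0,y)$ are $O(|y|^{\alpha-3/2})$. Here (b) handles two derivatives in $z''$, and (a) handles the others.

At the same point, the chain rule gives $\nabla^2R=2\re\nabla^2H+O(|y|^{2\alpha-2})$. Hence $|\nabla^2R|\lesssim|y|^{\alpha-3/2}$. The exponent is greater than $-1$, so $\nabla R$ is H\"older continuous up to the edge. As $R$ vanishes on the edge, $dR$ is a real matrix times $dy$ there. This proves the claims about $c$ and $R$.

On the discs of radius comparable to $|y|^{1/2}$ used in Lemma \ref{L:holder}, we now know that $R=O(|y|)$. After rescaling such a disc to unit size, all derivatives of $R$ are bounded on the concentric half-size disc, by Cauchy's estimates for $F$. Interpolation bounds the first derivative at the center by $O(|y|^{1-\varepsilon})$. Thus $L_jR=O(|y|^{1/2-\varepsilon})$, which is the estimate for $b'$.
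\end{proof}

The boundary values of $a$ and $c$ can be read off from $F|_M$. First, let $z(t)$ be a horizontal $C^1$ curve in $M$. Its translates in $y$ are tangent to the span of the $L_j$. Differentiate $F$ along them and let $y\to0$. Since $L_jF$ is continuous and $b'\to0$, we find that
\begin{equation}\label{E:hor}
w(t)=F(z(t))\text{ is a horizontal $C^1$ curve, and }\ \dot w'=a\,\dot z' .
\end{equation}
Second, if $z_1\to z$ in $M$ with $z_1'=z'$, then
\begin{equation}\label{E:vert}
\wt\vartheta_{F(z)}\big(F(z_1)-F(z)\big)=c(z)\,\vartheta_z(z_1-z)+o(|z_1-z|).
\end{equation}
To prove this, let $t=|z_1-z|$. Join $z$ to $z_1$ within their slice by going up to $y=te$, across, and down. Along this path $dz'=0$, so
\[
\wt\vartheta_{F(z)}\circ dF=c\,\vartheta+O(t^\alpha|y|^{\alpha-1}).
\]
The error integrates to $O(t^{2\alpha})=o(t)$, and $c\,\vartheta$ is continuous. This gives \eqref{E:vert}.

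\begin{lemma}\label{L:inv}
The matrices $a(0)$ and $c(0)$ are invertible.
\end{lemma}

\begin{proof}
The map $G=F^{-1}$ extends to some wedge at $0\in\wt M$, so everything above applies to it. Call its matrices $\wt a$ and $\wt c$. By \eqref{E:hor}, on the edge near $0$,
\begin{equation}\label{E:aa}
(\wt a\circ F)\,a=I .
\end{equation}

Now let $z\in M$ have coordinates $x=(0,\sigma)$, with $\sigma\to0$ in $\R^d$, and put $w=F(z)$. Then $|w'|\lesssim|\sigma|^\alpha$, and $w''=c(0)\sigma+o(|\sigma|)$ by \eqref{E:vert}.

Lift the segment from $w'$ to $0$ to a horizontal curve from $w$ to a point $w_1\in\wt M$ with $w_1'=0$. Along horizontal curves $|dw''|\lesssim|w|\,|dw'|$. Hence
\[
w_1''=w''+O(|\sigma|^{2\alpha})=c(0)\sigma+o(|\sigma|).
\]
By \eqref{E:hor}, $G$ maps this curve to a horizontal curve of length $O(|\sigma|^\alpha)$ starting at $z$. The same reasoning gives $G(w_1)''=\sigma+o(|\sigma|)$. On the other hand, \eqref{E:vert} for $G$ gives $G(w_1)''=\wt c(0)c(0)\sigma+o(|\sigma|)$. So $\wt c(0)c(0)=I$.
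\end{proof}

\subsection{Proof of Proposition \ref{P:change}}

We have $dz'_1\wedge\dots\wedge dz'_m\wedge\vartheta_1\wedge\dots\wedge\vartheta_d=\kappa_0\,dz_1\wedge\dots\wedge dz_n$, with $\kappa_0$ smooth and nonvanishing. By \eqref{E:blocks},
\[
u=\frac{\kappa_0}{\wt\kappa_0\circ F}\det\begin{pmatrix}a&b\\ b'&c\end{pmatrix}.
\]
Each term of the determinant contains as many entries of $b$ as of $b'$. By Lemma \ref{L:blocks}, $u$ is therefore continuous up to the edge, where
\begin{equation}\label{E:u}
u=\frac{\kappa_0}{\wt\kappa_0\circ F}\,\det a\,\det c .
\end{equation}
It is nonzero near $0$ by Lemma \ref{L:inv}.

Where $F|_M$ is smooth, \eqref{E:hor} and \eqref{E:vert} show that its differential is block triangular, with diagonal blocks $a$ and $c$. There $u$ is smooth and $F$ is a local diffeomorphism. This proves (i).

For (ii) we need an extension of $F^{-1}$ whose values lie in $W$. The wedge used in Lemma \ref{L:inv} need not have this property, so we construct another one.

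\begin{lemma}\label{L:section}
There are a wedge $\wt W$, with edge $\wt U\Subset F(U)$, and a holomorphic map $G:\wt W\to W$, continuous up to the edge, with boundary values $F^{-1}$, such that $|r\circ G|\gtrsim|\wt y|$.
\end{lemma}

\begin{proof}
Since $W$ is small, $|R-c(0)y|$ is at most a small multiple of $|y|$ on $\overline W$. In particular, $|R|$ is comparable to $|y|$.

Let $\wt W$ have a small edge and a short, narrow cone about $c(0)e$. Then $F(\partial W)$ does not meet $\wt W$. Indeed, $R=0$ on the edge of $W$, and $|R|$ is bounded below on its top. On the lateral boundary of the cone, the direction of $R$ stays away from that of $c(0)e$. Finally, if $x\in\partial U$ and $|R|$ is small, then $F(x,y)$ is close to the compact set $F(\partial U\times\{0\})$, which omits $0$.

Thus $F:W\cap F^{-1}(\wt W)\to\wt W$ is a proper local biholomorphism. Its domain contains $(0,te)$ for small $t>0$. It is therefore a covering of the simply connected set $\wt W$. Let $G$ be a holomorphic section. Then $|r\circ G|$ is comparable to $|R\circ G|=|\wt y|$. Every cluster value of $G$ at a point $w$ of the edge lies on $M$ and is mapped to $w$, so it equals $F^{-1}(w)$.
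\end{proof}

Let $dv$ be the volume form on $M$ determined by the real coframe $(\re dz',\im dz',\vartheta)$, and define $d\wt v$ in the same way. We claim that for every continuous $f$ with compact support in $\wt U$,
\begin{equation}\label{E:cv}
\int_M(f\circ F)\,|\det a|^2\det c\;dv=\pm\int_{\wt M}f\,d\wt v .
\end{equation}

Let $\pi$ be the projection $(\wt x,\wt y)\mapsto(\wt x,0)$, and put $F_t(x)=\pi(F(x,te))$. These maps are smooth and converge uniformly to $F|_M$ as $t\to0$. For small $t$ they have the same degree $\pm1$ over the support of $f$ as the homeomorphism $F$. So $\int F_t^*(f\,d\wt v)=\pm\int f\,d\wt v$.

Next, $\pi^*dw'=dw'$. Since $d\wt y=\im\wt\vartheta$, the form $\pi^*\wt\vartheta$ differs from $\wt\vartheta$ by a smooth matrix times $\im\wt\vartheta$. In the real coframes, the differential of $F_t$ thus has the form
\[
\begin{pmatrix}a&O(t^{\alpha-1})\\ O(t^{1/2-\varepsilon})&c(x,0)+o(1)\end{pmatrix},
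\]
with $a$ regarded as a real linear map. Its determinant converges uniformly to $|\det a|^2\det c$. This proves \eqref{E:cv}.

Let $\wt a$ now denote the first block of the differential of the map $G$ from Lemma \ref{L:section}. By Lemma \ref{L:holder}, after shrinking $\wt W$, it is continuous up to the edge. Its boundary values are determined by \eqref{E:hor}, so \eqref{E:aa} still holds. Apply \eqref{E:cv} with
\[
f=\psi\,\wt\kappa_0^{-1}\;\overline{(g\circ G)\det\wt a}.
\]
By \eqref{E:aa} and \eqref{E:u},
\begin{equation}\label{E:identity}
\int_M(\psi\circ F)\,u\,\bar g\;\frac{dv}{\kappa_0}=\pm\int_{\wt M}\psi\;\overline{(g\circ G)\det\wt a}\;\frac{d\wt v}{\wt\kappa_0}.
\end{equation}
Define $\varpi$ by $dv/\kappa_0=\mathrm{const}\cdot\varpi\,dx$ and $\varpi(0)=1$.

By the Cauchy--Binet formula, $(g\circ G)\det\wt a=\sum_I\beta_I(\wt x)\,h_I$. Here the $\beta_I$ are smooth, and each $h_I$ is $g\circ G$ times an $m\times m$ minor of the complex Jacobian matrix of $G$. The $h_I$ are holomorphic. By Cauchy's estimates and Lemma \ref{L:section},
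\[
|h_I|\lesssim[g]_k\,|\wt y|^{-k-m}.
\]
The right side of \eqref{E:identity} is the limit of the corresponding integrals over translates of $\wt M$ into $\wt W$. Lemma \ref{L:bv}(a), applied to each $h_I$, bounds it by $C_k\|\psi\|_{C^{k+m+1}}[g]_k$. This is \eqref{E:bell}. \qed

\section{Proof of Corollary \ref{C:P}}\label{S:5}

\begin{proof}[Proof of Corollary \ref{C:P}]
Suppose that $p\in\Sigma$. Choose $\rho>0$ so that $K=M\cap\{|z-p|\le\rho\}$ is compact and has property (P). Take a function $\phi$ as in the definition of that property, with $A>2/\rho^2$.

The function $\phi-2|z-p|^2/\rho^2$ is strictly plurisubharmonic near $K$. It is nonnegative at $p$, and at most $-1$ on $K\cap\{|z-p|=\rho\}$. It therefore has a local maximum on $\Sigma$, contrary to Theorem \ref{T:local}. So $F$ is smooth, and it is a diffeomorphism by Proposition \ref{P:change}(i).
\end{proof}

\begin{remark}\label{R:examples}
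Global minimality cannot simply be dropped from Theorem \ref{T:main}: every homeomorphism of the totally real torus $(S^1)^n\subset\C^n$ is CR.

Neither can compactness. Let $M=S^3\times\C\subset\C^3$, and let $\beta>1$ be a noninteger. Then
\[
F(z_1,z_2,z_3)=\big(z_1,\,z_2,\,z_3+(1-z_1)^\beta\big)
\]
is a CR diffeomorphism of $M$ of class $C^\beta$. Its singular support is the complex line $\{(1,0)\}\times\C$, in accordance with Theorem \ref{T:local}.

Dividing the last factor by a lattice gives a compact, globally minimal counterexample in a manifold that is not Stein. So the strictly plurisubharmonic function on $\C^n$ is essential as well.
\end{remark}

\end{document}
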